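# Almost sure local well-posedness for quasilinear wave equations in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study general quasilinear wave systems $g^{\alpha\beta}(u,\partial u)\partial_\alpha\partial_\beta u=f(u,\partial u)$ on $\mathbb R\times\mathbb T^3$. The sharp deterministic condition for local well-posedness in $H^s$ is $s>3$, and the scaling exponent is $5/2$. We prove that Gaussian data of any regularity $s>2$ almost surely generate a unique classical solution. This is optimal, since for $s\le 2$ such data need not be twice differentiable. The main difficulty is the mean field created by the high frequencies, which is not random and could focus. We rule this out by combining Gaussian concentration, Schauder estimates for null hypersurfaces, and a normal form in a wave packet norm.

## 1. Introduction

We consider the Cauchy problem
$$
\begin{cases} g^{\alpha\beta}(U)\,\partial_\alpha\partial_\beta u=f(U),\qquad U=(u,\partial u),\qquad (t,x)\in\mathbb R\times\mathbb T^3,\\ u|_{t=0}=u_0,\quad \partial_tu|_{t=0}=u_1,\end{cases}\tag{1.1}
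$$
where $u$ takes values in $\mathbb R^q$. The functions $g$ and $f$ are smooth, $g$ is symmetric, $g^{00}=-1$, and $g^{ij}+g^{0i}g^{0j}$ is positive definite. We assume no null condition, conservation law or smallness.

Energy estimates give local well-posedness in $H^s\times H^{s-1}$ for $s>7/2$ [14]. After improvements in [2, 16, 23], Smith and Tataru [22] reached $s>3$. (These papers mostly treat metrics $g(u)$, for which all exponents are lower by one.) Lindblad's counterexamples [19] show that $s>3$ is sharp in general, although special equations do better [1]. The scaling exponent is $5/2$.

Since the work of Bourgain [4] and Burq–Tzvetkov [8], it is known that random data can behave much better than the worst case. For derivative wave equations, Chanillo, Czubak, Mendelson, Nahmod and Staffilani [10] bounded the individual Picard iterates. Bringmann then constructed solutions.

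**Theorem 1.1** ([6]). *Let $s\geq 1.984$. For the Wiener randomization of any pair in $H^s(\mathbb R^3)\times H^{s-1}(\mathbb R^3)$, the equation $-\partial_t^2u+\Delta u=|\nabla u|^2$ almost surely has a local solution.*

The deterministic threshold for that equation is $s=2$. The idea of [6] is to let the high frequencies evolve on a background built from the independent low frequencies. It has since been developed much further, see for example [7, 9, 11]. In all these works the principal part of the equation is fixed. Our aim is to treat the case where the metric itself depends on the rough solution, and to find the exact threshold for classical solutions.

Let $(e_k)_{k\in\mathbb Z^3}$ be the real trigonometric basis of $L^2(\mathbb T^3)$, and let $\omega_k^0,\omega_k^1$ be independent standard Gaussian vectors in $\mathbb R^q$. We take
$$
u_0=\sum_k a_k^0\,\omega^0_k\,e_k,\qquad u_1=\sum_k a_k^1\,\omega_k^1\,e_k,\qquad |a_k^0|+\langle k\rangle^{-1}|a_k^1|\le C_0\langle k\rangle^{-s-3/2},\tag{1.2}
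$$
where $a_k^0,a_k^1$ are deterministic matrices. In the model case $a_k^0=\langle k\rangle^{-s-3/2}I$, the function $u_0$ lies almost surely in $H^\sigma$ for all $\sigma<s$, but not in $H^s$. We write $u^N$ for the smooth solution obtained by keeping only the terms with $|k|\le N$.

**Theorem 1.2** (Main theorem). *Let $s>2$. There is $\epsilon>0$ such that the following holds almost surely. For some $T(\omega)>0$ and all large dyadic $N$, the solution $u^N$ exists on $[0,T(\omega)]$, and $(u^N,\partial_tu^N)$ converges in*
$$
C_t^0\big(C_x^{2+\epsilon}\times C_x^{1+\epsilon}\big)\qquad\text{and in}\qquad C_t^0\big(H_x^{\sigma}\times H_x^{\sigma-1}\big)\ \text{ for all }\sigma<s.
$$
*The limit is the unique $C^2$ solution of (1.1) with data (1.2). If instead $s\le2$ and $a_k^0=\langle k\rangle^{-s-3/2}I$, then almost surely there is no $C^2$ solution.*

The threshold is thus one derivative below the deterministic one and half a derivative below scaling. We know of no published result that lowers the regularity threshold of (1.1) by randomization.

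**Remark 1.3.** Suppose $g$ and $f$ satisfy our assumptions only on an open set $\mathcal O$. Then the theorem holds on the event that $U(0)$ takes values in $\mathcal O$: exhaust $\mathcal O$ by compact sets and modify $g,f$ outside each of them. This covers compressible potential flow, timelike minimal hypersurfaces, and the analogue $-\partial_t^2u+\Delta u=\partial_1|\nabla u|^2$ of the equation in [6].

**Remark 1.4.** The proof uses the pointwise bound on the coefficients in (1.2), so it does not treat the Wiener randomization of an arbitrary $H^s$ function. We make no claim about weak solutions for $s\le2$, or about equations $g(u)\partial^2u=Q(\partial u,\partial u)$ at the shifted exponent $s>1$.

We now sketch the proof. The task is to keep $\partial^2u$ bounded. Let $\mathbb E_M$ denote averaging over the Gaussians with $|k|>M$, and let $K$ be slightly larger than $M$. While $\partial^2u$ is bounded, the energy estimate makes the solution a Lipschitz function of the Gaussians. By concentration, the frequency $K$ part of $u-\mathbb E_Mu$ is then almost as small in $L^\infty$ as the data.

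The mean $\mathbb E_Mu$ solves a wave equation forced by the covariance of the high frequencies. If $s$ is close to $2$, energy estimates give it almost no extra regularity, whereas Strichartz estimates would need a full derivative. We instead split its frequency $K$ part into $O(K)$ angular sectors and show that each sector of $\partial^2\mathbb E_Mu$ is smaller than $K^{-1}$. Two facts make this possible.

1. Waves at angle $\theta$ to a given sector carry a fraction $\theta^2$ of the variance, and a normal form gains the factor $(K\theta^2)^{-1}$. The product is exactly $K^{-1}$.
2. Such sector bounds are propagated, although the metric is only $C^{1+\epsilon}$. Because the metric itself solves a wave equation, its null hypersurfaces are $C^{2+\epsilon}$ and it scatters wave packets non-resonantly.

**Remark 1.5.** Conditioning on low frequencies comes from [5, 6]. The structure of $\mathrm{Ric}(L,L)$ used in Lemma 4.1 is from [16, 22]. Our wave packet norm is a Besov variant [20] of Smith's Hardy space for Fourier integral operators [21]. Its propagation was studied in [13] for coefficients with about two derivatives. The first fact above is a wave analogue of the Glassey–Strauss representation and the division lemma of kinetic theory [3, 12], and the mean field is analogous to high-frequency backreaction in relativity [15]. Physical space proofs of bilinear estimates appear in [17].

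## 2. Notation and Preliminaries

Fix $0<\epsilon\le\min\{(s-2)/3,1/10\}$, and then $\kappa>0$ sufficiently small depending on $\epsilon$. Implicit constants may depend on $g,f,C_0,\epsilon,\kappa$ and on the a priori bound $D$ below. The constants in exponents $O(\kappa)$ are absolute.

We write $\partial=(\partial_t,\nabla)$, let $\nabla^j$ stand for any spatial derivative of order $j$, and suppress indices. Since $g^{00}$ is constant, derivatives and differences of $g$ multiply only $\nabla\partial$, never $\partial_t^2$. Functions on $\mathbb T^3$ are viewed as periodic functions on $\mathbb R^3$. The *spectrum* of a function is the support of its spatial Fourier transform.

### 2.1 Function spaces

A *multiplier at scale $N$* has symbol $p(\xi/N)$, with $p$ in a bounded subset of $C_c^\infty$. It is *annular* if $p$ vanishes near the origin. We write $P_N$ and $P_{\le N}$ for the Littlewood–Paley projections. If $b$ is Lipschitz and $P$ is a multiplier at scale $N$ on $\mathbb R^d$, then
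$$
P,\quad N[b,P],\quad [b\nabla,P]\qquad\text{have kernels }\ O\big(N^d\langle N(x-x')\rangle^{-10}\big).\tag{2.1}
$$
The last operator annihilates constants, so it maps bounded sets in $C^\epsilon$ to functions of size $O(N^{-\epsilon})$.

Fix an even $\psi\in C_c^\infty(\{\frac14<|\rho|<4\})$ equal to one for $\frac13\le|\rho|\le3$. Fix also a radial $\psi_0\in C_c^\infty(\mathbb R^2)$ equal to one on the unit disc. For $\nu\in S^2$, let $Q_{K,\nu}$ have symbol $\psi(\xi\cdot\nu/K)\,\psi_0(K^{-1/2}\xi_\perp)$, where $\xi_\perp$ is the component of $\xi$ orthogonal to $\nu$. Set
$$
\|F\|_{Z_K}=\sup_{\nu}\|Q_{K,\nu}F\|_{L^\infty_{t,x}}.
$$
A function has *packet size $Y$ at frequency $N$* if it is a sum of $O(N)$ functions of size $O(Y)$ whose spectra lie in $\{|\xi|\sim N\}$ and in finitely overlapping cones of aperture $N^{-1/2}$. By an angular partition of unity, $N^{-j}\nabla^jP_NF$ has packet size $\|F\|_{Z_N}$. In particular,
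$$
\|P_NF\|_{L^\infty}\lesssim N\|F\|_{Z_N}.\tag{2.2}
$$

### 2.2 Energy estimates and concentration

The following facts are classical [14, 24].

**Lemma 2.1.** *Smooth solutions of (1.1) can be continued as long as $\|U\|_{C^1_x}$ stays bounded. If $u,u'$ are solutions on $[0,T]$, $T\le1$, with $U,U'$ bounded by $D$ in $C^1_x$, then*
$$
\|U-U'\|_{L^\infty_tL^2_x}\lesssim\|U(0)-U'(0)\|_{L^2}.
$$
*If $u$ is smooth, then also $\|U\|_{L^\infty_tH^\sigma_x}\lesssim_\sigma1+\|U(0)\|_{H^\sigma}$ for $\sigma\ge1$.*

**Lemma 2.2.** *Let $\mathbb P$ be a standard Gaussian measure, and let $X$ be $\lambda$-Lipschitz on a Borel set $E$. Then $\widetilde X(\omega)=\inf_{\omega'\in E}\big(X(\omega')+\lambda|\omega-\omega'|\big)$ extends $X$ and satisfies*
$$
\mathbb P\big(|\widetilde X-\mathbb E\widetilde X|>\lambda\theta\big)\le2e^{-\theta^2/2}.
$$
*If $\mathbb P(E)\ge p$, then the variance of $X$ under $\mathbb P(\,\cdot\,|E)$ is $O(\lambda^2\log(2/p))$.*

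*Proof.* The extension is $\lambda$-Lipschitz, so the first claim is Gaussian concentration [18]. For the second, integrate the tail bound $\min(1,2p^{-1}e^{-\theta^2/2})$. ∎

## 3. The truncated equations

Fix $D\ge 1$, $T\le1$ and a large dyadic $N_*$. In Sections 3–5 we write $u=u^{N_*}$, so that $\omega$ ranges over a finite-dimensional space.

A *sign change* multiplies each dyadic block $\{\omega_k:M/2<|k|\le M\}$, and the block $|k|\le1$, by $\pm1$. There are $2N_*$ sign changes. Let $\Omega_0=\Omega_0(N_*,T,D)$ be the set of $\omega$ such that, after every sign change, the solution exists on $[0,T]$ and satisfies
$$
\|U\|_{L_t^\infty C_x^{1+\epsilon}}\le D.\tag{3.1}
$$
By Lemma 2.1, this set is closed. On it, $\partial U$ is bounded in $C^\epsilon_x$ and $\|U\|_{H^j}\lesssim_j N_*^j$. Our main estimate improves (3.1) at high frequencies.

**Proposition 3.1.** *There is $T_0(D)>0$ such that the following holds for $T\le T_0(D)$ and $N_*\ge N_*(D)$. There is a set $\Omega_1\subset\Omega_0$, invariant under sign changes, with $\mathbb P(\Omega_0\setminus\Omega_1)\le N_*^{-100}$, on which*
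$$
\|P_KU\|_{L^\infty([0,T]\times\mathbb T^3)}\lesssim K^{-1-5\epsilon/4}\qquad\text{for all dyadic }K\ge N_*^{1/5}.
$$

No lower bound on $\mathbb P(\Omega_0)$ is assumed. We will average only over points where (3.1) holds, so the equation itself never has to be modified.

A *level* is a dyadic number $M\ge N_*^{1/10}$. An *$M$-fiber* is obtained by fixing the $\omega_k$ with $|k|\le M$. If $\omega,\omega'\in\Omega_0$ lie in the same $M$-fiber, Lemma 2.1 and (1.2) give
$$
\|U-U'\|_{L^\infty_tL^2_x}\lesssim M^{-5/2-3\epsilon}|\omega-\omega'|.\tag{3.2}
$$

**Lemma 3.2.** *There is a Borel set $\Omega_1\subset\Omega_0$, invariant under sign changes, with $\mathbb P(\Omega_0\setminus\Omega_1)\le N_*^{-100}$, such that for every level $M$:*

1. *each $M$-fiber either misses $\Omega_1$ or meets it with conditional probability at least $N_*^{-101}$;*
2. *if $\omega,\omega'\in\Omega_1$ lie in the same $M$-fiber and $K\le M^{1+2\kappa}$ is dyadic, then $\|P_{\le K}(U-U')\|_{L^\infty}\le M^{-1-2\epsilon}$.*

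*Proof.* For $M\ge N_*$ the fibers are points, so let $M<N_*$. By (3.2) and Bernstein's inequality, each component of $P_{\le K}U(t,x)$ is Lipschitz along fibers with constant $O(M^{-1-3\epsilon+3\kappa})$. Extend it along each fiber as in Lemma 2.2. The extension is a Borel function, because $\Omega_0$ is closed.

Remove the points where the extension differs from its fiber average by more than a small multiple of $M^{-1-2\epsilon}$. They have probability at most $2\exp(-M^\epsilon)$. Do this for all $M,K$ and all $(t,x)$ in an $M^{-2}$-net, and also remove the images of these points under sign changes. Since $\partial U$ is bounded, the remaining set satisfies (2).

Next go through the levels in decreasing order. At each level, discard the fibers in which the current set has conditional probability below $N_*^{-101}$. This costs probability at most $N_*^{-101}$ per level. It preserves the invariance under sign changes, and each fiber of a higher level is either kept whole or discarded. ∎

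From now on, $\mathbb E_M$ denotes the normalized Gaussian average over the intersection of an $M$-fiber with $\Omega_1$. Then $\mathbb E_M\mathbb E_{M'}=\mathbb E_M$ for $M'\ge M$. Changing all signs above $M$ shows that
$$
\mathbb E_M(u,\partial_tu)|_{t=0}\ \text{ has spectrum in }\{|\xi|\le M\}.\tag{3.3}
$$

We now define the background. Fix a level $M$, an $M$-fiber meeting $\Omega_1$, and a dyadic $K$ with
$$
M^{1+\kappa/2}\le K\le(2M)^{1+\kappa}.\tag{3.4}
$$
Choose a dyadic $J\sim K^{1-2\kappa^2}$, and put $K_0=K^{1-\kappa^2}$ and $R_N=1+N/K$. Thus $M\ll J\ll K_0\ll K$. Define
$$
\bar u=P_{\le J}\mathbb E_Mu,\qquad \bar U=(\bar u,\partial\bar u),\qquad \bar g=g(\bar U),\qquad \Box=\bar g^{\alpha\beta}\partial_\alpha\partial_\beta,\qquad w=u-\bar u.
$$

**Lemma 3.3.** *For solutions $u,u'$ corresponding to points of $\Omega_1$ in the fiber, and for $j\ge0$:*

(a) *$|(w,\partial w)|\lesssim J^{-1-\epsilon}$ and $|\nabla\partial w|\lesssim J^{-\epsilon}$.*

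(b) *$\bar U$, $\partial\bar U$ and $\Box\bar U$ are bounded in $L_t^\infty C_x^\epsilon$. Moreover, $|\Box\nabla^j\bar U|\lesssim J^j$ and $\Box\bar u=f(\bar U)+O(K^{-1})$.*

(c) *For $N\ge J$, we have $|N^{-j}\Box\nabla^jP_Nu|\lesssim R_NN^{-1-\epsilon}$.*

(d) *For a multiplier $P$ at scale $N\ge J$, we have $\|\Box P(u-u')\|_{L^\infty_tL^2_x}\lesssim R_N\|U-U'\|_{L^\infty_tL^2_x}$.*

*Proof.* We have $(w,\partial w)=P_{>J}U+P_{\le J}(U-\mathbb E_MU)$. So (a) follows from (3.1) and Lemma 3.2. In particular, $\bar g-g(U)=O(K^{-1})$.

Differentiating (1.1) gives $g^{\alpha\beta}(U)\partial_\alpha\partial_\beta U=\mathcal R$, with $\mathcal R$ bounded in $C^\epsilon_x$. For a multiplier $P$ at scale $N\ge J$, it follows from (2.1) that
$$
\Box PU=P\mathcal R+[g(U),P]\nabla\partial U+(\bar g-g(U))\nabla\partial PU=P\mathcal R+O(R_NN^{-\epsilon}).
$$
Taking $P=J^{-j}\nabla^jP_{\le J}$ and averaging gives the bound for $\Box\nabla^j\bar U$. The cases $j=0,1$ show that $\Box P_{\le J}U-P_{\le J}\mathcal R$ is $O(J^{-\epsilon})$ with gradient $O(J^{1-\epsilon})$. Hence it is bounded in $C^\epsilon_x$.

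For annular $P$ we have $P\mathcal R=O(N^{-\epsilon})$. Writing $N^{-j}\nabla^jP_Nu=N^{-1}P\nabla u$ gives (c). Since $\Box u=f(\bar U)+O(K^{-1})$, summing (c) over $N>J$ completes (b).

For (d), apply the same decomposition to $u-u'$. Here $g^{\alpha\beta}(U)\partial_\alpha\partial_\beta(u-u')$ is bounded pointwise by $C|U-U'|$. ∎

## 4. The adapted null frame

Fix $t_1\in[0,T]$ and arbitrary Euclidean coordinates $x=(x_1,y)\in\mathbb R\times\mathbb R^2$. Two null hypersurfaces of $\bar g$ pass through the plane $\{t=t_1,\ x_1=0\}$. Write either one as $\Sigma=\{x_1=\varphi(t,y)\}$.

Put $r=x_1-\varphi$. Let $\bar U_0$ and $\bar g_0$ be the restrictions of $\bar U$ and $\bar g$ to $\Sigma$, extended independently of $r$. The function $\varphi$ solves the eikonal equation
$$
\partial_t\varphi=-\bar g_0^{0j}\mathsf n_j\pm\big((\bar g_0^{0j}\mathsf n_j)^2+\bar g_0^{ij}\mathsf n_i\mathsf n_j\big)^{1/2},\qquad \mathsf n=(1,-\nabla_y\varphi),\qquad\varphi(t_1)=0.\tag{4.1}
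$$
The letter $b$ will denote any smooth function of $(\bar U,\bar U_0,\nabla_y\varphi)$, and may change from line to line.

In the coordinates $(t,r,y)$, the component $\bar g_0^{rr}$ vanishes. Hence the principal symbol of $\bar g_0$ is that of
$$
\Box_\Sigma=L\underline L+\Delta_\gamma,\qquad L=\partial_t+v\cdot\nabla_y,\qquad \underline L=\ell\,\partial_r-L+v'\cdot\nabla_y,\qquad \Delta_\gamma=\gamma^{AB}\partial_{y_A}\partial_{y_B}.
$$
The coefficients $v,v',\ell,\gamma$ are of type $b$ and independent of $r$. The field $L$ generates $\Sigma$, the matrix $\gamma$ is the inverse metric of its time slices, and $\ell=2\bar g_0(dt,dr)$ satisfies $|\ell|\sim1$.

The symbols $\partial,\nabla$ continue to refer to the coordinates $(t,x)$, while $\partial_r,\nabla_y$ refer to $(t,r,y)$. In the former coordinates, $L=\partial_t+b\nabla$ and $\underline L=-\partial_t+b\nabla$. Therefore
$$
\Box_\Sigma-\Box=(\bar g_0-\bar g)\nabla\partial+\sum b\,(\partial b)\nabla.\tag{4.2}
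$$

**Lemma 4.1** (Null hypersurfaces). *If $T_0$ is small, then $\varphi$ exists on $[0,t_1]\times\mathbb R^2$ and*
$$
|\nabla_y\varphi|\le1,\qquad\|\nabla_y^2\varphi\|_{C^\epsilon_y}\lesssim1,\qquad|\nabla_y^j\varphi|\lesssim_jJ^{j-1}\quad(j\geq1).
$$
*Moreover, $\Delta_\gamma\varphi=b\zeta+\sum b\,\partial\bar U|_\Sigma$ for a function $\zeta(t,y)$ with $\|\zeta\|_{C^\epsilon_y}+\|L\zeta\|_{C^\epsilon_y}\lesssim1$.*

*Proof.* Let $\chi=-2\ell^{-1}\nabla_y^2\varphi+\sum b\,\partial\bar U$ be the null second fundamental form. Let $\Gamma$ denote the Christoffel symbols of $\bar g$, and let $\Gamma_\alpha$ be their trace with the free index lowered. We use the Raychaudhuri equation and the coordinate formula for the Ricci tensor:
$$
L\operatorname{tr}\chi=\Gamma^0_{\alpha\beta}L^\alpha L^\beta\operatorname{tr}\chi-|\chi|^2-\mathrm{Ric}(L,L),
$$
$$
\mathrm{Ric}_{\alpha\beta}=-\tfrac12\Box\bar g_{\alpha\beta}+\tfrac12(\partial_\alpha\Gamma_\beta+\partial_\beta\Gamma_\alpha)+\sum b\,\partial\bar U\,\partial\bar U .
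$$
Set $\zeta=\operatorname{tr}\chi+L^\alpha\Gamma_\alpha$. The derivatives of $\Gamma_\alpha$ cancel in $L\zeta$. So $L\zeta$ is a sum of terms $b\,\Box\bar U$ and terms quadratic in $(\nabla_y^2\varphi,\partial\bar U)$.

Assume as a bootstrap hypothesis that $|\nabla_y\varphi|\le 1$ and $\|\nabla_y^2\varphi\|_{C^\epsilon}\le C_1$. Differentiating (4.1) gives $|L\nabla_y\varphi|\lesssim1$, and hence $|\nabla_y\varphi|\lesssim T$. If $T_0$ is small depending on $C_1$, then $\|\nabla_y\varphi\|_{C^\epsilon}\le1$, and the flow of $v$ is bi-Lipschitz with constant $2$. Lemma 3.3(b) now yields
$$
\|\zeta(t)\|_{C^\epsilon}\lesssim1+T(1+C_1)^2.
$$
The Schauder estimate for $\Delta_\gamma$ on unit balls gives the same bound for $\|\nabla_y^2\varphi\|_{C^\epsilon}$. This closes the bootstrap if $C_1$ is large and $T_0$ is small.

Finally, differentiate (4.1) $j$ times. Induction on $j$ and interpolation with the bound for $\nabla_y^2\varphi$ give $|L\nabla_y^j\varphi|\lesssim\|\nabla_y^j\varphi\|_{L^\infty}+J^{j-1}$. Gronwall's inequality completes the proof. ∎

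It follows that each $b$ is bounded in $C_x^{1+\epsilon}$, and that $\partial b$ is bounded. By interpolation, each further spatial derivative costs at most $J^{1+\kappa^2/2}\ll K_0$.

We call an error *negligible* if it is $O(K^{-n})$ for every $n$, or $O(N^{-n})$ when it concerns a frequency $N\ge K$. Such errors will be dropped, and all statements about spectra are understood up to them. Thus $b$ and $\partial b$ have spectrum in $\{|\xi|\le K_0\}$.

By non-stationary phase, a function with spectrum in a ball of radius $N\ge K_0$ in one of the coordinate systems $x$ and $(r,y)$ has spectrum in a ball of radius $CN$ in the other. The frequency dual to $x_1$ equals the frequency dual to $r$.

We write $m$ for multipliers in $y$ at fixed $(t,r)$, and $\Pi_\mu$ for the corresponding Littlewood–Paley projections. Here $\mu\in K^{1/2}2^{\mathbb N_0}$, and $\Pi_{K^{1/2}}$ includes all lower frequencies. Expand $|\eta|^2/\gamma(\eta,\eta)$ in a Fourier series in $\arg\eta$. This shows that every annular $m$ at scale $\mu$ can be written as
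$$
m=\sum_kb_k\,\mu^{-2}\Delta_\gamma m_k.\tag{4.3}
$$
The $m_k$ are annular at scale $\mu$, with polynomially growing seminorms. The $b_k$ are independent of $r$ and decay rapidly in $k$. We may therefore treat such sums as finite.

**Lemma 4.2.** *Let $X$ have packet size $Y$ at frequency $N$, and let $m$ be at scale $\mu\gtrsim N^{1/2}$. Then*
$$
|m(bX)|\lesssim\frac{\mu^2}{N}\,Y,\qquad|[m,b]X|\lesssim\Big(\min\big(1,\tfrac\mu N\big)+N^{-\epsilon}\Big)Y.
$$

*Proof.* First let $b=1$, and fix $(t,r_0,y_0)$. Subtract from $x_1$ the tangent plane of $r_0+\varphi$ at $y_0$, and rescale $x_1$ by $N$ and $y-y_0$ by $\mu$. Then $mX(t,r_0,y_0)$ is the pairing of $X$ with a kernel
$$
k_1\big(x_1-\tilde\varphi(y)\big)\,k_2(y).
$$
Here $k_1,k_2$ are Schwartz functions, $\tilde\varphi$ vanishes to second order at $0$, and $\|\nabla_y^2\tilde\varphi\|_{C^\epsilon}\lesssim N/\mu^2\lesssim1$.

The part of this kernel with $y$-frequency $2^j$ has $L^1$ norm $O(2^{-(2+\epsilon)j})$. It sees only those frequencies of $X$ with $|\xi_y+\xi_1\nabla_y\varphi(t,y_0)|\lesssim2^j\mu$, and hence only $O(4^j\mu^2/N)$ packets. Summing over $j$, and using also (2.2), we get $|mX|\lesssim\min(\mu^2/N,N)Y$.

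For the commutator, $\Pi_{\le\mu}b$ contributes $O(\mu^{-1}\min(\mu^2/N,N)Y)$ by (2.1). Each $\Pi_{\mu'}b$ with $\mu'>\mu$ contributes $O(\mu'^{-1-\epsilon}\min(\mu'^2/N,N)Y)$. Summation gives the second estimate, and then the first follows for general $b$. ∎

We next isolate the structure of the coefficients in (4.2). Let $h$ denote any of the functions $K_0^{-j}\nabla^j\partial\nabla\bar u$. They are bounded in $C_x^\epsilon$.

A function $a=O(\langle Kr\rangle^C)$ with spectrum in $\{|\xi|\lesssim K_0\}$ is *non-resonant* if, for every annular $m$ at a scale $K^{1/2}\le\mu\lesssim K_0$,
$$
ma=\sum b\,(Kr)^j\,m'h+\sum b\,m'\zeta+O\big(\mu^{-1}\langle Kr\rangle^C\big),\tag{4.4}
$$
where the $m'$ are annular at scale $\mu$.

**Lemma 4.3.** *The functions $b$, $\partial b$, $K(\bar g-\bar g_0)$ and $K^{-j}\nabla^{j+1}\bar g$ are non-resonant. So are $\nabla_y\Pi_{>\mu}b$ and $\mu\Pi_{>\mu}b$, if $b$ is independent of $r$. The class is closed under multiplication by $b$.*

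*Proof.* By (2.1), $mb$ is $O(\mu^{-1})$, and $[m,b]$ has norm $O(\mu^{-1})$ on $L^\infty_y$. This proves the first and last claims.

The components of $\partial\bar U$ are of the form $b$ or $h$, except for $\partial_t^2\bar u$. By Lemma 3.3(b), the latter equals $\sum bh+b+O(K^{-1})$. Since $J\ll K$, the Taylor expansion
$$
h|_\Sigma=\sum_{j<n}\frac{(-r)^j}{j!}\,\partial_1^jh+O\big((J|r|)^n\big),
$$
with $n$ large, shows that $\partial\bar U|_\Sigma$ is non-resonant. The same expansion applies to $K(\bar U-\bar U_0)$, and hence to $K(\bar g-\bar g_0)$.

By (4.3), $m\nabla_y^2\varphi=\sum b_km_k\Delta_\gamma\varphi+O(\mu^{-1})$. So $\nabla_y^2\varphi$ is non-resonant by Lemma 4.1. The chain rule and (4.1) now cover $\partial b$. Similarly, $K^{-j}\nabla^{j+1}\bar g=b\,K^{-j}\nabla^{j+1}\bar U+O(K^{-1})$.

Finally, an annular multiplier applied to $\nabla_y\Pi_{>\mu}b$ or $\mu\Pi_{>\mu}b$ gives a sum of terms $m'\nabla_yb$ with $m'$ annular at the same scale. ∎

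We now write the wave equation as a first-order system in this frame. Given a function $F$ and a frequency $N\ge K_0$, we call
$$
X=N^{-j}\nabla^j\partial F\quad\text{the \emph{fields} of }F,\qquad H=\Box\big(N^{-j}\nabla^jF\big)\quad\text{its \emph{residuals}}.
$$

**Lemma 4.4.** *For every field $X$, there is a combination of fields $X'=\sum bX_i$ such that*
$$
\mathcal E_0=\underline LX-NX'\qquad\text{and}\qquad\mathcal E_1=LX'+N^{-1}\Delta_\gamma X
$$
*are finite sums of terms $R_N\,aX_i$ and $bH_i$. Here the $a$ are non-resonant, the $X_i$ are fields, and the $H_i$ are residuals.*

*Proof.* Let $W=N^{-j}\nabla^jF$. If $X=\nabla W$, take $NX'=\underline LX$. Then $\mathcal E_0=0$ and $N\mathcal E_1=\Box\nabla W+(\Box_\Sigma-\Box)\nabla W$. This has the required form by (4.2) and Lemma 4.3.

If $X=\partial_tW$, take $NX'=\underline LX-\Box W$, in which $\partial_t^2W$ cancels. Then $\mathcal E_0=\Box W$ and
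$$
N\mathcal E_1=(\Box_\Sigma-\Box)\partial_tW+[\Box,\partial_t]W-b\nabla\Box W.
$$
It remains to substitute $\nabla\Box W=\Box\nabla W+(\nabla\bar g)\nabla\partial W$ and $\nabla\partial_t^2W=-\Box\nabla W+b\nabla\partial\nabla W$. ∎

For a field $X$ and a multiplier $m$, define the errors
$$
e_0=\underline L\,mX-N\,mX',\qquad e_1=L\,mX'+N^{-1}\Delta_\gamma\,mX.
$$
Since $\partial_rX$ and $\nabla_yX$ have the form $N\sum bX_i$, we obtain
$$
e_0=m\mathcal E_0+N\sum[b,m](b'X_i),\qquad e_1=m\mathcal E_1+\sum[b\nabla_y,m](b'X_i).\tag{4.5}
$$
Here $b'$ is also of type $b$, and the coefficient inside each commutator is independent of $r$.

## 5. The conditional mean

Put
$$
Y_M(K)=\sup_{\Omega_1}\|\mathbb E_M\partial u\|_{Z_K},\qquad Y_M^*(K)=\sup_{K'\ge K}Y_M(K').
$$
The goal of this section is the following estimate.

**Proposition 5.1** (Control of the mean). *If $T_0$ is small and $N_*$ is large, then $Y_M(K)\le K^{-2-5\epsilon/4}$ for every level $M$ and every dyadic $K\ge M^{1+\kappa}$.*

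For $M\ge N_*^2$, this follows from $\|U\|_{H^j}\lesssim N_*^j$. We argue by downward induction on $M$. So we assume the proposition for all levels above $M$, and we work in the setting of (3.4).

### 5.1 The bilinear estimate

Space-time integrals are taken over $[0,t_1]\times\mathbb R^3$. Let
$$
\|\Psi\|=\sup_t\big\|\langle Kr\rangle^n\Psi(t)\big\|_{L^1_{r,y}}.
$$
An estimate for this norm is understood to hold for every $n$, with constants depending on $n$.

We call $\Psi$ *radially localized* if its frequency $\rho$ dual to $r$ lies within $O(K_0)$ of $\{K/4\le|\rho|\le4K\}$. A *test function* is a radially localized $\Psi$ with
$$
\|L\Psi\|+\sum_\mu\frac{\mu^2}K\,\|\Pi_\mu\Psi\|\lesssim1.\tag{5.1}
$$
Test functions are preserved by multiplication by $b$ or $Kr$. They are also preserved by the operators $K^{-1}\partial_r$, $K\partial_r^{-1}$ and $m$. This follows from (2.1) and the bounds on $b$.

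For a possibly random function $X$, set
$$
\|X\|_*=\sup_{t,r,y}\,\langle Kr\rangle^{-C}\big(\mathbb E|X(t,r,y)|^2\big)^{1/2}.
$$
The background and the test functions are always deterministic with respect to this expectation.

**Lemma 5.2** (Bilinear estimate). *Let $N\ge K$ and $NK^{-1/2}\le\mu\lesssim N$, and put $\tau=N^2/(K\mu^2)$. Consider the fields of $F_1$ at a frequency $N_1\in[K_0,N]$ and the fields of $F_2$ at frequency $N_2=N$. Suppose that, for all fields $X$ of $F_i$ and all $m$ at scale $\mu$ (annular if $i=1$),*
$$
\|m(bX)\|_*\lesssim A_i,\qquad\|[m,b]X\|_*\lesssim\tau E_i,\qquad\|e_0\|_*\lesssim K\tau E_i.\tag{5.2}
$$
*Suppose also that, for $i=1$,*
$$
N_i\|e_1\|_*\lesssim NE_i.\tag{5.3}
$$
*For a test function $\Psi$ and such fields and multipliers, let*
$$
I=\mathbb E\int\Psi\;m_1X_1\;m_2X_2,\qquad\mathcal B=\tau(A_1A_2+A_1E_2+E_1A_2).
$$

(a) *If (5.3) also holds for $i=2$, then $|I|\lesssim\mathcal B$.*

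(b) *Suppose that $N=K$, that $F_1,F_2$ are deterministic, and that $F_1$ has spectrum in $\{|\xi|\lesssim K_0\}$. Then $I=O(\mathcal B)+\sum\int\Xi\,e_1$. Here each $e_1$ belongs to a field of $F_2$ and a multiplier at scale $\mu$. Each $\Xi$ is radially localized and satisfies $\tau^{-1}\|\Xi\|+\|L\Xi\|\lesssim A_1+E_1$.*

The proof is given in Section 7.

### 5.2 The quadratic term

Expand (1.1) around $\bar U$ and apply $\mathbb E_M$. With $\tilde w=\mathbb E_Mw=P_{>J}\mathbb E_Mu$, we obtain
$$
\Box\tilde w+B\cdot(\tilde w,\partial\tilde w)=\mathcal Q+\big(f(\bar U)-\Box\bar u\big),\tag{5.4}
$$
where
$$
B=g'(\bar U)\nabla\partial\bar u-f'(\bar U),\qquad\mathcal Q=\sum b\,\mathbb E_M\big[\partial w\,\nabla\partial w\big]+O(J^{-2-2\epsilon}).
$$
The remainder contains the quadratic Taylor remainders, which are bounded by Lemma 3.3(a), and the term $\mathbb E_M[w\nabla\partial w]$. For the latter we use $\mathbb E_M|w|\lesssim J^{-2-\epsilon}$. This follows from (3.1), (3.2), Lemma 2.2 and the inequality $\|P_{\le J}F\|_{L^\infty}\lesssim J^{1/2}\|F\|_{H^1}$.

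The coefficient $B$ is non-resonant, and $|\mathcal Q|\lesssim J^{-1-2\epsilon}$. The last term in (5.4) has spectrum in $\{|\xi|\le K_0\}$.

**Lemma 5.3.** *If $\Psi$ is a test function with $y$-frequencies $O(K_0)$, then*
$$
\Big|\int\Psi\,\mathcal Q\Big|\lesssim S:=K^{-\epsilon/2}\,Y_M^*(J)+K^{-2-3\epsilon/2}.
$$

*Proof.* The remainder in $\mathcal Q$ is acceptable, and we absorb $b$ into $\Psi$. Choose a dyadic $N_0\sim M^{1+2\kappa}$, so that $K\ll N_0\lesssim K^{1+2\kappa}$. Write $w=\sum_{N\ge N_0}w_N$, with $w_{N_0}=P_{\le N_0}w$ and $w_N=P_Nu$ for $N>N_0$.

Consider a pair $w_{N'},w_{N''}$, and let $N=\max(N',N'')$. The function $\Psi$ has spectrum in $\{|\xi|\lesssim K\}$. So the pair is negligible unless $N',N''\ge N/8$.

If $N\le8N_0$, put $M'=M$. Otherwise, let $M'$ be the largest level with $M'^{1+\kappa}\le N/8$; then $M'>M$. In both cases $M'\ge N^{1-3\kappa}$. On each $M'$-fiber, split both factors into their $\mathbb E_{M'}$-mean and their fluctuation. The mixed terms have mean zero.

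Each of the two remaining terms has the form $N\,\mathbb E_{M'}\int\Psi X_1X_2$, where $X_1,X_2$ are fields at frequency $N$. With $\mu_N=NK^{-1/2}$, we decompose
$$
X_1X_2=\Pi_{\le\mu_N}X_1\,\Pi_{\le\mu_N}X_2+\sum_{\mu_N<\mu\lesssim N}\big(\Pi_\mu X_1\,\Pi_{\le\mu}X_2+\Pi_{\le\mu/2}X_1\,\Pi_\mu X_2\big).
$$
We estimate the first term directly, noting that $\tau=1$ for $\mu=\mu_N$. We estimate the other $O(\log N)$ terms by Lemma 5.2(a).

The hypotheses of that lemma are checked as follows. Let $X$ be a field or $R_N^{-1}$ times a residual. Suppose that, for every deterministic kernel $\mathcal K(y')=O(\mu^2\langle\mu(y-y')\rangle^{-10})$,
$$
\Big(\mathbb E_{M'}\Big|\int\mathcal K(y')X(t,r,y')\,dy'\Big|^2\Big)^{1/2}\lesssim A.\tag{5.5}
$$
Then (2.1), (4.5) and Lemma 4.4 give
$$
\|[m,b]X\|_*\lesssim A/\mu,\qquad\|e_0\|_*\lesssim(R_N+N/\mu)A,\qquad\|e_1\|_*\lesssim R_NA.
$$
Hence (5.2) and (5.3) hold with $A_i=A$ and $E_i=R_NA$.

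*Case 1: The fluctuations.* By (3.2) and Lemma 3.3(d), the functions $X$ and $N^{-1}\partial_1X$ are Lipschitz in $\omega$ with values in $L^2_x$, with constant $O(M'^{-5/2-3\epsilon})$. We use the trace inequality
$$
\|X(t,r,\cdot)\|_{L^2(\text{unit square})}\lesssim N^{1/2}\|X\|_{L^2_x}+N^{-1/2}\|\partial_1X\|_{L^2_x}.
$$
It shows that the integral in (5.5) is Lipschitz with constant $O(\mu N^{1/2}M'^{-5/2-3\epsilon})$. By Lemma 2.2 and Lemma 3.2(1), the bound (5.5) holds with
$$
A=N^{-1-2\epsilon}\,\frac\mu N.
$$
Since $\tau(\mu/N)^2=K^{-1}$, the contribution is
$$
\lesssim N\cdot R_N\,K^{-1}N^{-2-4\epsilon}\log N\lesssim K^{-2}N^{-3\epsilon}.
$$

*Case 2: The means.* By (3.1) and Lemma 3.3(c), the bound (5.5) holds with $A=N^{-1-\epsilon+O(\kappa)}$. We keep $E_i=R_NA$, but we improve $A_i$ by Lemma 4.2.

The means are sums of dyadic pieces at frequencies between $J$ and $N$. If $N\le 8N_0$, their fields have packet size $Y'=Y_M^*(J)$. Otherwise the induction hypothesis gives packet size $Y'=N^{-2-5\epsilon/4}$. We may therefore take
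$$
A_i=\min\big(A,\ N^{O(\kappa)}\mu^2Y'/N\big).
$$
The contribution is $O(R_N^2N^{-\epsilon+O(\kappa)}Y')$. For $N\le8N_0$, this is $O(K^{-\epsilon/2}Y_M^*(J))$. For larger $N$, it is $O(K^{-2}N^{-2\epsilon})$.

Averaging over the $M'$-fibers and summing over $N$ proves the lemma. ∎

### 5.3 Control of the mean

Let $G=\sum_{K/C_2\le K'\le C_2K}P_{K'}\mathbb E_Mu$, where $C_2$ is a large absolute constant. Put
$$
Y=Y_M^*\big(K/(8C_2)\big)+K^{-2-3\epsilon/2},\qquad c=\kappa^2/2.
$$
The fields of $G$ at frequency $K$ have packet size $Y$. Its residuals are $O(KY)$. To see this, apply to (5.4) the multiplier that defines $K^{-j}\nabla^jG$, and use (2.1), (2.2) and the pointwise bound for $\mathcal Q$.

Lemma 4.2 and (4.5) now give, for fields $X$ of $G$ and $m$ at scale $\mu\geq K^{1/2}$,
$$
\|m(bX)\|_*\lesssim\frac{\mu^2}K\,Y,\qquad\|[m,b]X\|_*\lesssim Y,\qquad\|e_0\|_*\lesssim KY.\tag{5.6}
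$$
The trivial bound for $e_1$ is $KY$. The next lemma shows that, after integration against a test function, we gain a full power of $K$.

**Lemma 5.4.** *Let $X$ be a field of $G$, and let $m$ be at a scale $K^{1/2}\le\mu\lesssim K_0$. If $\Xi$ is radially localized and $\frac{\mu^2}{K}\|\Xi\|+\|L\Xi\|\lesssim1$, then*
$$
\Big|\int\Xi\,e_1\Big|\lesssim(T+K^{-c})Y+S.
$$

*Proof.* Call a number $\mathcal J$ *admissible* if $|\int a\Psi X|\lesssim\mathcal J$ for all non-resonant $a$, all test functions $\Psi$ and all fields $X$ of $G$. Clearly $KY$ is admissible.

**Step 1: If $\mathcal J$ is admissible, then $|\int\Xi e_1|\lesssim TY+\mathcal J+S$.**

We use (4.5). Let $\Psi$ be the transpose of $m$ applied to $\Xi$. It is a test function with $y$-frequencies $O(K_0)$. The terms $aX_i$ in $\mathcal E_1$ contribute $O(\mathcal J)$.

For a residual, Lemma 4.3 gives
$$
\Box(K^{-j}\nabla^jG)=K^{-j}\nabla^j\Box G+\sum aX_i.
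$$
After integration by parts, $\Box G$ is paired with $K^{-j}\nabla^j(b\Psi)$. This is the sum of a test function $\Psi'$ with $y$-frequencies $O(K_0)$ and an error of norm $O(K^{-1})$. The error contributes $O(TY)$. By (5.4) and the choice of $C_2$,
$$
\int\Psi'\,\Box G=\int\Psi'\big(\mathcal Q-B\cdot(G,\partial G)\big).
$$
This is $O(S+TY+\mathcal J)$, by Lemma 5.3 and the bound $|G|\lesssim Y$.

It remains to treat $[b\nabla_y,m](b'X_i)$. Split $b=b_<+b_>$, where $b_<=\Pi_{\le\mu}b$. By (2.1) and (5.6), both $[b_<\nabla_y,m](b'X_i)$ and $b_>\nabla_ym(b'X_i)$ are $O(\mu^2Y/K)$. So they contribute $O(TY)$. The remaining term is
$$
-\int\Psi\,b_>\nabla_y(b'X_i)=\int(\nabla_yb_>)\,b'\Psi\,X_i+\int(\mu b_>)\,b'\big(\mu^{-1}\nabla_y\Psi\big)X_i.
$$
It is $O(\mathcal J)$ by Lemma 4.3.

**Step 2: If $\mathcal J$ is admissible, then so is $(T+K^{-c})Y+K^{-c}(\mathcal J+S)$.**

Write $\int a\Psi X=\sum_\mu\int a\Psi\,\Pi_\mu X$. The terms with $\mu\le8K^{1/2}$ are $O(TY)$. For the others, split $\Psi=\Pi_{\le\mu/8}\Psi+\Pi_{>\mu/8}\Psi$. By (5.1) and (5.6), the second parts contribute $O(TY)$ in total.

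In the first parts, we may replace $a$ by $ma$, with $m$ annular at scale $\mu$. Thus only $\mu\lesssim K_0$ matter, and we can insert (4.4). Its error term contributes
$$
\lesssim\sum_{\mu\lesssim K_0}\mu^{-1}\,\frac{\mu^2}K\,Y\lesssim K^{-\kappa^2}Y.
$$
We absorb the factors $b(Kr)^j$ into the test function, which we again call $\Psi$. Let $\tau=K/\mu^2$. Two kinds of terms remain.

*The terms $\int\Psi\,m'h\,\Pi_\mu X$.* Apply Lemma 5.2(b) with $F_1=\nabla\bar u$, $N_1=K_0$ and $F_2=G$. By (5.6), we may take $A_2=E_2=Y/\tau$.

By Lemma 3.3(b), the fields of $F_1$ are bounded in $C^\epsilon$ and its residuals are bounded. For annular $m$, (4.5) therefore gives
$$
\|m(bX_1)\|_*\lesssim\mu^{-\epsilon},\qquad\|[m,b]X_1\|_*\lesssim\mu^{-1},\qquad\|e_0\|_*\lesssim K_0/\mu,\qquad\|e_1\|_*\lesssim1.
$$
So we may take $A_1=\mu^{-\epsilon}$ and $E_1=K_0/K$. Together with Step 1, this bounds the term by $CK^{-\kappa^2}(Y+\mathcal J+S)$.

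*The terms $\int\Psi\,m'\zeta\,\Pi_\mu X$.* By (4.3) and the definition of $e_1$,
$$
\Pi_\mu X=\tau\sum_kb_k\big(e_1-L\,m_kX'\big),
$$
where $e_1$ belongs to $X$ and $m_k$. By Lemma 4.1 and (2.1), both $m'\zeta$ and $Lm'\zeta$ are $O(\mu^{-\epsilon})$. Hence $\Xi=\tau b_k\Psi\,m'\zeta$ satisfies $\|\Xi\|+\|L\Xi\|\lesssim\tau\mu^{-\epsilon}$.

Apply Step 1 to $\int\Xi e_1$. In $\int\Xi\,Lm_kX'$, integrate by parts and use (5.6). The result is $O(\mu^{-\epsilon}(Y+\mathcal J+S))$.

There are $O(\log K)$ values of $\mu$, so Step 2 follows.

**Step 3.** Starting from $\mathcal J=KY$, apply Step 2 a fixed number $\lceil2/c\rceil$ of times. This shows that $(T+K^{-c})Y+S$ is admissible. Step 1 then proves the lemma. ∎

*Proof of Proposition 5.1.* We first test the equation against a wave packet. Let $z(t)$ solve $\dot z=v(t,z)$ with $z(t_1)=0$. Put $\psi_1(\rho)=\psi(\rho)/\rho$ and
$$
\phi=K^2\,\check\psi_1(Kr)\,\check\psi_0\big(K^{1/2}(y-z(t))\big).
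$$
Since $v$ is Lipschitz, $\|\phi\|+\|L\phi\|\lesssim1$.

Apply Lemma 5.4 with $\Xi=\phi$, with $X=\partial_1G$, and with a multiplier $m$ at scale $K^{1/2}$ that fixes $\phi$. Here $X'=K^{-1}\partial_r\underline LG$, which vanishes at $t=0$ by (3.3). Integration by parts gives
$$
\int\phi\,e_1=\int_{t=t_1}\phi\,X'-\int\big(L\phi+\phi\operatorname{div}v\big)\,mX'+K^{-1}\int\phi\,\Delta_\gamma mX.
$$
The last two terms are $O(TY)$ by (5.6). Since $\varphi(t_1)=0$, the first term is a nonzero constant times $Q\underline LG(t_1,0)$. Here $Q=Q_{K,\nu}$, and $\nu$ is the $x_1$-direction.

At $t=t_1$ we have
$$
\underline L=-\partial_t+\Big(\bar g_0^{01}\pm\sqrt{(\bar g_0^{01})^2+\bar g_0^{11}}\Big)\partial_1+b\nabla_y,
$$
with the sign from (4.1). By Lemma 4.2, freezing these coefficients at $y=0$ costs $O(K^{-\epsilon}Y)$. Also, $Q\nabla_yG=O(K^{-1/2}Y)$. Using both signs, we recover $Q\partial_tG$ and $Q\partial_1G$.

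The fiber, the time $t_1$ and the Euclidean coordinates were arbitrary. So for $K$ as in (3.4),
$$
Y_M(K)\lesssim(T+K^{-c})\,Y_M^*\big(K/(8C_2)\big)+K^{-\epsilon/2}\,Y_M^*(J)+K^{-2-3\epsilon/2}.\tag{5.7}
$$

To solve this inequality, define the decreasing weight
$$
W(K)=K^{-2-5\epsilon/4}\max\big(1,M^{1+\kappa}/K\big)^{6/\kappa},
$$
and let $\Theta=\sup_KY_M(K)/W(K)$, which is finite. There are three ranges of $K$.

- If $K\le M^{1+\kappa/2}$, then $Y_M(K)\lesssim1$ and $W(K)\ge M^{1/2}$. So $Y_M(K)\le W(K)$.
- If $K\ge(2M)^{1+\kappa}$, then $Y_M(K)\le Y_{2M}(K)\le W(K)$ by induction.
- In the range (3.4), we have $W(K/(8C_2))\lesssim W(K)$ and $W(J)\lesssim K^{13\kappa}W(K)$. For small $T_0$ and large $N_*$, (5.7) therefore gives $Y_M(K)\le\frac12(\Theta+1)W(K)$.

Thus $\Theta\le\max\big(1,\frac12(\Theta+1)\big)$, and so $\Theta\le1$. This completes the induction. ∎

## 6. Proof of the main theorem

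*Proof of Proposition 3.1.* Take $\Omega_1$ from Lemma 3.2. Given $K\ge N_*^{1/5}$, choose the level $M$ with $M^{1+\kappa}\le K<(2M)^{1+\kappa}$. By Lemma 3.2(2), Proposition 5.1 and (2.2),
$$
|P_KU|\le|P_K(U-\mathbb E_MU)|+|P_K\mathbb E_MU|\lesssim M^{-1-2\epsilon}+K\cdot K^{-2-5\epsilon/4}\lesssim K^{-1-5\epsilon/4}.\qquad∎
$$

*Proof of Theorem 1.2.* First, we fix a set of full probability. Standard Gaussian tail bounds show that, almost surely, the dyadic block of $U(0)$ at frequency $N$ has $L^2$ norm at most $N^{-1}$ and $C^{1+\epsilon}$ norm at most $N^{-\epsilon}$, for all large $N$. Let the integer $D_0(\omega)$ bound the sum of the $C^{1+\epsilon}$ norms of all blocks, and put $D=D_0+2$.

Apply Proposition 3.1 and the Borel–Cantelli lemma for each integer value of $D$. We find a dyadic $N_1(\omega)$ such that
$$
\omega\notin(\Omega_0\setminus\Omega_1)(N,T',D)\qquad\text{for all dyadic }N\ge N_1\text{ and all }T'\in N^{-10}\mathbb N\cap(0,T_0(D)].
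$$
We may enlarge $N_1$ as needed, and we set $T=N_1^{-10}$.

Second, we prove by induction on dyadic $N\ge N_1$ that, after every sign change, $u^N$ exists on $[0,T]$ and
$$
\|U^N\|_{L^\infty_tC_x^{1+\epsilon}}\le D_0+1-N^{-\epsilon/40}.\tag{6.1}
$$
As long as $\|U^N\|_{C^{1+\epsilon}}\le D$, Lemma 2.1 and Sobolev embedding give
$$
\|\partial_tU^N\|_{C^{1+\epsilon}}\lesssim N^4.\tag{6.2}
$$
This proves (6.1) for $N=N_1$.

Assume the claim for $N/2$. Suppose that (6.1) holds for $N$ on $[0,jN^{-10}]$, where $jN^{-10}<T$; this is true for $j=0$. By (6.2), we have $\omega\in\Omega_0(N,T',D)$ for $T'=(j+1)N^{-10}$.

Proposition 3.1 then applies on $[0,T']$ to both $U^N$ and $U^{N/2}$, with all sign changes. We use it for frequencies $K\ge N^{1/5}$. For lower frequencies, we use Lemma 2.1 and Bernstein's inequality. This gives, on $[0,T']$,
$$
\|U^N-U^{N/2}\|_{C^{1+\epsilon}}\lesssim N^{-\epsilon/20}+N^{(5/2+\epsilon)/5}N^{-1}\lesssim N^{-\epsilon/20}.\tag{6.3}
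$$
For large $N_1$, (6.3) and the bound for $N/2$ imply (6.1) on $[0,T']$. Iterating in $j$ completes the induction.

Third, we pass to the limit. By (6.3), $U^N$ converges in $C_t^0C_x^{1+\epsilon}$. By the equation, $\partial_t^2u^N$ converges uniformly. So the limit is a $C^2$ solution, and it is unique by Lemma 2.1. The same lemma bounds $U^N$ in $L_t^\infty H_x^{\sigma-1}$ for every $\sigma<s$. Interpolation then gives convergence in these spaces.

Finally, let $s\le2$ and $a_k^0=\langle k\rangle^{-s-3/2}I$. Then $\sum_k|k|^4\langle k\rangle^{-2s-3}|\omega_k^0|^2=\infty$ almost surely. Hence $u_0\notin H^2(\mathbb T^3)$, and there is no $C^2$ solution. ∎

## 7. Proof of the bilinear estimate

*Proof of Lemma 5.2.* We omit the expectation from the notation. All products are estimated by the Cauchy–Schwarz inequality in $\omega$. Put $\sigma=N/(K\mu)$. Then
$$
\mu^{-1}+K^{-1}\lesssim\sigma\lesssim\tau\le1,\qquad\sigma^2K=\tau.\tag{7.1}
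$$

**Step 1: An energy identity.** For fields $X_i$ and multipliers $m_i$ as in the lemma, write $G_i=m_iX_i$ and $p_i=N_im_iX_i'$. By the definition of the errors,
$$
\underline LG_i=p_i+e_{0,i},\qquad Lp_i+\Delta_\gamma G_i=N_ie_{1,i}.
$$
By (5.2),
$$
\|p_i\|_*+\|\partial_rG_i\|_*\lesssim NA_i,\qquad\|\nabla_y^jG_i\|_*\lesssim\mu^jA_i.
$$

Multiply the equation for $Lp_1$ by $\Phi p_2$ and the equation for $Lp_2$ by $\Phi p_1$, where $\Phi$ is chosen below. Add the results and integrate by parts in $L$ and $\nabla_y$. In the terms $\Phi\,\gamma(\nabla_yp_1,\nabla_yG_2)$ and $\Phi\,\gamma(\nabla_yp_2,\nabla_yG_1)$, substitute $p_i=\underline LG_i-e_{0,i}$ and integrate by parts in $\underline L$. This gives
$$
\begin{aligned}
\int\underline L\Phi\;\gamma(\nabla_yG_1,\nabla_yG_2)={}&\int L\Phi\;p_1p_2+\int\gamma\big(\nabla_y\Phi,\ p_1\nabla_yG_2+p_2\nabla_yG_1\big)\\
&+\int\Phi\,\big(N_1p_2\,e_{1,1}+N_2p_1\,e_{1,2}\big)+\mathrm{Err}.
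\end{aligned}\tag{7.2}
$$

The error consists of three kinds of terms: boundary terms at $t=0$ and $t=t_1$, terms in which a derivative falls on a coefficient $b$, and the term $\int e_{0,1}\operatorname{div}_y(\Phi\gamma\nabla_yG_2)$ with its symmetric counterpart. Hence
$$
|\mathrm{Err}|\lesssim N^2\|\Phi\|A_1A_2+\big(\mu^2\|\Phi\|+\mu\|\nabla_y\Phi\|\big)K\tau\,(E_1A_2+A_1E_2).\tag{7.3}
$$

**Step 2: One normal form.** For a radially localized $\Psi$, let $I(\Psi)$ be the integral in the lemma, and put
$$
\mathcal N(\Psi)=\|\Psi\|+\|L\Psi\|+\sigma\|\nabla_y\Psi\|.
$$
We claim that
$$
I(\Psi)=\sum I'\big(\sigma\,b\,\nabla_y\Psi^\sharp\big)+\sum\int\Xi\,e_{1,2}+O\big(\mathcal N(\Psi)\mathcal B\big).\tag{7.4}
$$
Here $\Psi^\sharp$ is $\Psi$ or $K\partial_r^{-1}\Psi$. Each $I'$ is a bounded multiple of an integral of the same type as $I$, with other fields and multipliers. Finally,
$$
\Xi=\tau\,b\,\big(K\partial_r^{-1}\Psi\big)\,\frac{p_1}{N}.\tag{7.5}
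$$

By (4.3), it suffices to consider $\mu^{-2}\int b_k\Psi\,(\Delta_\gamma G_1)G_2$. Integrate by parts once in $y$. If the derivative falls on $\Psi$, we get a term $I'$, since $\mu^{-1}\lesssim\sigma$. If it falls on a coefficient, we get $O(\mu^{-1}\|\Psi\|A_1A_2)$, which is acceptable by (7.1). The main term is
$$
-\mu^{-2}\int b_k\Psi\;\gamma(\nabla_yG_1,\nabla_yG_2).
$$
Choose $\Phi=\ell^{-1}b_k\,\partial_r^{-1}\Psi$. Then
$$
\|\Phi\|+\|L\Phi\|\lesssim K^{-1}\mathcal N(\Psi),\qquad b_k\Psi=\underline L\Phi+L\Phi-v'\cdot\nabla_y\Phi.
$$
By (7.1), the term $L\Phi$ gives an acceptable error. The term $v'\cdot\nabla_y\Phi$ gives a term $I'$ and an acceptable error. To the term $\underline L\Phi$ we apply (7.2), divided by $\mu^2$.

Since $\mu^{-2}K^{-1}N^2=\tau$, the term with $L\Phi\,p_1p_2$ is $O(\mathcal N(\Psi)\mathcal B)$. The same holds for the term with $e_{1,1}$, by (5.3), and for $\mathrm{Err}$, by (7.3). The term with $e_{1,2}$ gives (7.5).

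The term with $\nabla_y\Phi$ carries the factor $\mu^{-2}K^{-1}N\mu=\sigma$. In it we write
$$
p_i=N_i\sum\big(b\,m_iX+[m_i,b]X\big),
$$
where the $X$ are fields of $F_i$. The commutators are acceptable by (5.2), and so are the terms in which $\nabla_y$ falls on $\ell^{-1}b_k$. What remains is a sum of terms $I'$. Throughout, the multiplier acting on $F_1$ stays annular. This proves (7.4).

**Step 3: Two iterations.** Let $\Psi$ be a test function. By (5.1), $\|\Pi_{>1/\sigma}\Psi\|\lesssim K\sigma^2=\tau$. Up to an error $O(\mathcal B)$, we may therefore replace $\Psi$ by $\Pi_{\le1/\sigma}\Psi$.

Let $\Psi'=\sigma b\nabla_y\Psi^\sharp$. By Bernstein's inequality, (2.1) and (5.1),
$$
\mathcal N(\Psi)+\mathcal N(\Psi')\lesssim1,\qquad\sigma\|\nabla_y\Psi'\|\lesssim\sigma^2K=\tau.
$$
Apply (7.4) to $I(\Psi)$, and then to each term $I'(\Psi')$. The terms of type $I'$ produced by the second application are trivially $O(\tau A_1A_2)$. Thus
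$$
I=O(\mathcal B)+\sum\int\Xi\,e_{1,2},
$$
with $\Xi$ as in (7.5) for $\Psi$ or $\Psi'$.

In case (a), each term of the sum is $O(\tau A_1E_2)$. This proves (a).

In case (b), $p_1$ has spectrum in $\{|\xi|\lesssim K_0\}$, so $\Xi$ is radially localized. We have $\|\Xi\|\lesssim\tau A_1$. Moreover, $Lp_1=N_1e_{1,1}-\Delta_\gamma G_1$ is $O(KE_1+\mu^2A_1)$. Since $\tau=K/\mu^2$, this gives $\|L\Xi\|\lesssim A_1+\tau E_1$, which proves (b). ∎
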